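\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RN}{{\mathbb{R}^N}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{Coupling functions layer by layer, with applications to uniqueness for Hartree and Choquard equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We prove two inequalities for the layers of radial functions and deduce from them the uniqueness of ground states for Hartree and Choquard equations. A model case is the variational problem
\begin{align*}
E_\alpha&=\inf_{u\in M_\alpha} I(u),\\
I(u)&=\int_\RN|\nabla u|^2dx-\frac12\int_\RN (K*|u|^2)|u|^2dx,\\
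M_\alpha&=\{u\in H^1(\RN);\ \|u\|_{L^2}^2=\alpha\},
\end{align*}
where $K\ge0$ is radial and nonincreasing. If $K=|x|^{-\gamma}$, a positive minimizer solves, after scaling, the case $p=2$ of the Choquard equation
\begin{equation}\label{eq:ch}
-\Delta u+u=(|x|^{-\gamma}*|u|^p)|u|^{p-2}u\quad\text{in }\RN .
\end{equation}

The Schwarz rearrangement shows that minimizers are radial, but not that they are unique. Lieb \cite{Lieb} proved uniqueness for $N=3$, $\gamma=1$, $p=2$. His result was extended to all positive solutions in \cite{MZ} and to the Newtonian kernel in other dimensions in \cite{CSV,KLR}; for nondegeneracy see \cite{Lenzmann}. These proofs use Newton's theorem to reduce \eqref{eq:ch} to ordinary differential equations. For other parameters, the results known to us are perturbative: $p$ is close to $2$ in the setting of Lieb \cite{Xiang}, or $\gamma$ is close to $0$ or $N$ \cite{Seok}. The general question is recorded as open in the survey \cite{MVguide}. It contains the planar polaron ($N=2$, $\gamma=1$, $p=2$) and the mass-critical Hartree equation ($\gamma=p=2$) for $N\ne4$.

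Our construction for $N\le2$ resembles the coupled rearrangement of Shibata \cite{Shibata}. He cuts two functions into layers and builds one function by adding the widths of the layers at equal height. The masses add and the Dirichlet integral drops strictly. The interaction terms of a system do not decrease, because nested layers interact through a minimum and
\begin{equation}\label{eq:min}
\min\{a,b\}+\min\{a',b'\}\le\min\{a+a',b+b'\}.
\end{equation}
This gives strict subadditivity, and hence stability of the \emph{set} of minimizers as in \cite{CL}. We show that this set is a single orbit. Given radial minimizers $u,v\in M_\alpha$, we match their layers at equal mass instead of equal height. For $N\le2$ we obtain $w\in M_\alpha$ with
\begin{equation}\label{eq:goal}
I(w)<\tfrac12\big(I(u)+I(v)\big)=E_\alpha\quad\text{unless } u=v .
\end{equation}
Uniqueness follows for every nonzero radial nonincreasing kernel that is not too singular, and also with traps and for systems (Theorem \ref{thm:min}).

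For $N\ge3$ the gradient inequality behind \eqref{eq:goal} is false. There we compare the layers of two solutions without forming $w$, and we use a multiplicative inequality which holds for Riesz kernels. The outcome is that \emph{for all $N\ge1$, all $0<\gamma<N$ and all subcritical $p\ge2$, equation \eqref{eq:ch} has exactly one positive solution up to translations, and this solution is nondegenerate} (Theorem \ref{thm:ch}). The range $p<2$ is not treated here.

Section \ref{sec:2} contains the rearrangement and the two inequalities. Section \ref{sec:3} applies the first to constrained minimizers, and Section \ref{sec:4} applies the second to \eqref{eq:ch}. Two auxiliary lemmas are proved in the Appendix.

\section{Rearrangement}\label{sec:2}

We write $B_r$ for the ball of radius $r$ centered at $0$, and we put $\omega_N=|B_1|$, $\omega_0=1$. A radial function is identified with its profile.

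\subsection{Layers and the height function}

We first recall a description of radial densities due to Delgadino, Yan and Yao \cite{DYY}. We work under the following condition.
\begin{itemize}
\item[(A)] $u\in H^1(\RN)\cap L^\infty(\RN)\cap C^1(\RN\setminus\{0\})$ is radial and positive, and $u'(r)<0$ for $r>0$.
\end{itemize}
Put $\rho=u^2/\|u\|_{L^2}^2$. The mass lying below the height $\rho(r)$ is
\[
s(r)=\int_\RN\min\{\rho(x),\rho(r)\}\,dx .
\]
It decreases from $1$ to $0$, and $s'(r)=\omega_Nr^N\rho'(r)$. The \emph{height function} $h=h_u$ is defined by $h(s(r))=\rho(r)$. For $y>0$, let $\beta_y$ be the uniform probability density on the centered ball of volume $1/y$.

\begin{proposition}\label{prop:h}
The function $h$ is bounded and satisfies
\begin{equation}\label{eq:h}
h\in C^2(0,1),\quad h,h',h''>0,\quad h(0+)=h'(0+)=0,\quad h'(1-)=\infty .
\end{equation}
Conversely, every bounded $h$ with \eqref{eq:h} is the height function of exactly one bounded, positive, radial probability density $\rho$ which is $C^1$ with $\rho'<0$ for $r>0$. Moreover,
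\begin{gather}
\rho=\int_0^1\beta_{h'(s)}\,ds,\label{eq:layer}\\
\int_\RN|\nabla\sqrt\rho|^2dx=\frac{N^2\omega_N^{2/N}}4\int_0^1\frac{(h')^{2+2/N}}{h\,h''}\,ds.\label{eq:fisher}
\end{gather}
\end{proposition}

\begin{proof}
Differentiating $h(s(r))=\rho(r)$ twice gives
\[
h'(s(r))=\frac1{\omega_Nr^N},\qquad h''(s(r))=\frac{N}{\omega_N^2r^{2N+1}|\rho'(r)|},
\]
and \eqref{eq:h} follows. For the converse, define $s(r)$ by the first of these formulas and put $\rho(r)=h(s(r))$. In both cases the right side of \eqref{eq:layer} at $x$ equals $\int_0^{s(|x|)}h'\,ds=\rho(x)$; in particular $\int\rho=1$. Finally, the substitution $s=s(r)$ gives $\int|\nabla\sqrt\rho|^2dx=\frac N4\int_0^1|\rho'|/(r\rho)\,ds$, which is \eqref{eq:fisher}.
\end{proof}

The dilation $\kappa^{1/2}u(\kappa^{1/N}x)$ has the height function $\kappa h_u$.

\subsection{Coupled rearrangement at equal mass}

Let $u$ and $v$ satisfy (A), with $\|u\|_{L^2}=\|v\|_{L^2}$. We define $u\star v$ as the positive radial function with
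\[
\|u\star v\|_{L^2}=\|u\|_{L^2},\qquad h_{u\star v}=\tfrac12(h_u+h_v).
\]
Thus each layer of $(u\star v)^2$ has as its volume the harmonic mean of the volumes of the corresponding layers of $u^2$ and $v^2$. For a single density, this interpolation and its effect on interaction energies were found in \cite{DYY}, in the study of aggregation--diffusion equations. We need the following version for two pairs of functions.

\begin{lemma}\label{lem:int}
Let $(u,v)$ and $(\phi,\psi)$ be two pairs as above. Let $V\ge0$ be radial and nondecreasing, and let $K\ge0$ be radial and nonincreasing with $K(\infty)=0$. Assume that the integrals on the right below are finite. Then
\begin{enumerate}
\item $2\int V(u\star v)^2\le\int Vu^2+\int Vv^2$;
\item $2\int(u\star v)^2(\phi\star\psi)^2\ge\int u^2\phi^2+\int v^2\psi^2$;
\item $2\int\big(K*(u\star v)^2\big)(\phi\star\psi)^2\ge\int(K*u^2)\phi^2+\int(K*v^2)\psi^2$.
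\end{enumerate}
Suppose in addition that $h_v=\kappa h_u$ and $h_\psi=\kappa'h_\phi$. Then (i) is strict if $V$ is nonconstant and $\kappa\ne1$; (ii) is strict if $\kappa\ne\kappa'$; and (iii) is strict if $K\not\equiv0$ and $(\kappa,\kappa')\ne(1,1)$.
\end{lemma}

Our first inequality concerns the gradient. Delgadino and Vaughan \cite{DV} studied Sobolev seminorms of the density $\rho$ under this interpolation. For Schr\"odinger equations one needs the seminorm of $\sqrt\rho$.

\begin{theorem}\label{thm:grad}
Let $N=1$ or $N=2$. Then $u\star v$ satisfies (A), and
\[
2\int_\RN|\nabla(u\star v)|^2dx\le\int_\RN|\nabla u|^2dx+\int_\RN|\nabla v|^2dx .
\]
If $N=1$, equality forces $u=v$. If $N=2$, it forces $h_v=\kappa h_u$ for some $\kappa>0$.
\end{theorem}

For $N\ge3$ this fails when $v$ is a dilation of $u$, because $\kappa^{2/N}$ is strictly concave.

Our second inequality holds in every dimension. For an integrable $f\ge0$, $f\not\equiv0$, put
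\[
F[f](r)=\int_{B_r}f\,dx\Big/\int_\RN f\,dx .
\]
If $f>0$ and $\varphi\ge0$ is bounded, radial, nonincreasing and nonzero, then
\begin{equation}\label{eq:cheb}
F[f\varphi]\ge F[f].
\end{equation}
Indeed, the $f$-average of $\varphi$ over $B_r$ is at least its $f$-average over the complement. The inequality is strict on $(0,\infty)$ if $\varphi$ is strictly decreasing. We show that \eqref{eq:cheb} survives a Riesz convolution.

\begin{theorem}\label{thm:mult}
Let $N\ge1$ and $K=|x|^{-\gamma}$ with $0<\gamma<N$. Let $\sigma,\rho$ be continuous, positive, integrable, radial and nonincreasing, and let $\varphi$ be as in \eqref{eq:cheb}. Then
\[
F\big[\sigma\,K*(\rho\varphi)\big]\ge F\big[\sigma\,K*\rho\big].
\]
\end{theorem}

\subsection{Proof of Lemma \ref{lem:int}}

We normalize all $L^2$ norms to $1$ and insert \eqref{eq:layer}. Note that $h_u'$ and $h_\phi'$ map $(0,1)$ homeomorphically onto $(0,\infty)$.

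(i): Up to a constant, $V$ is a superposition of indicator functions of complements of centered balls $B$. We have $\int_{B^c}\beta_y=1-\min\{|B|y,1\}$, which is convex in $y$. This proves (i). The midpoint inequality is strict when $1/|B|$ lies strictly between $h_u'(s)$ and $\kappa h'_u(s)$. If $\kappa\neq1$, this happens on an interval of $s$.

(ii): Since $\int\beta_y\beta_{y'}=\min\{y,y'\}$,
\[
\int u^2\phi^2=\int_0^1\!\!\int_0^1\min\{h_u'(s),h_\phi'(t)\}\,ds\,dt ,
\]
and (ii) follows from \eqref{eq:min}. The inequality \eqref{eq:min} is strict where $h_u'(s)-h_\phi'(t)$ and $\kappa h_u'(s)-\kappa'h_\phi'(t)$ have opposite signs. If $\kappa\ne\kappa'$, this is a nonempty open set.

(iii): Put $G(y_1,y_2,y_3)=\int(\beta_{y_1}*\beta_{y_2})\beta_{y_3}$, and define $r_i$ by $|B_{r_i}|=1/y_i$. Let $T$ be the open set of those $y$ for which $r_1,r_2,r_3$ are the side lengths of a nondegenerate triangle.

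\begin{claim*}
$G$ is concave. On $T$ it is $C^2$, and its Hessian in $(y_1,y_2)$ is negative definite.
\end{claim*}

The function $G$ is continuous, symmetric and homogeneous of degree one. We have
\[
G=y_1y_2y_3\int_{B_{r_1}}g(|x|)\,dx,\qquad g(r)=|B_{r_2}\cap(B_{r_3}+re_1)| .
\]
The function $g$ is Lipschitz, and $-g'$ is the area of the flat disc spanned by the intersection of the two spheres. So $g'(r_1)=-\omega_{N-1}(2S/r_1)^{N-1}$ on $T$, where $S$ is the area of the triangle, and $g'(r_1)=0$ a.e.\ outside $T$. Two differentiations give
\begin{gather*}
y_1^2\partial_1^2G=\frac{y_2y_3\,r_1g'(r_1)}N=-k\,r_1^2,\\
k=\frac{\omega_{N-1}\omega_N}{N}(2S)^{N-1}y_1y_2y_3\,\chi_T .
\end{gather*}
Since $k$ is symmetric, the matrix $H=(y_iy_j\partial_i\partial_jG)$, taken in the sense of distributions, has the diagonal $-k(r_1^2,r_2^2,r_3^2)$. Its row sums vanish by homogeneity. A symmetric $3\times3$ matrix with zero row sums is determined by its diagonal. Hence $H$ is $-k$ times the Gram matrix of the three side vectors of the triangle, oriented so that their sum is zero. The claim follows.

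Now write $K=\int\beta_y\,d\nu(y)$ with a measure $\nu\ge0$. Then
\[
\int(K*u^2)\phi^2=\iiint G(h_u'(s),h_\phi'(t),y)\,ds\,dt\,d\nu(y),
\]
and the claim gives (iii). For each $y$, the set of $(s,t)$ with $(h_u'(s),h_\phi'(t),y)\in T$ is open and nonempty. There the midpoint inequality is strict if $(\kappa,\kappa')\ne(1,1)$. \qed

\subsection{Proof of Theorem \ref{thm:grad}}

For $a,b,c>0$ put $\Phi(a,b,c)=b^{2+2/N}/(ac)$. If $N=2$, then $b=\Phi^{1/3}a^{1/3}c^{1/3}$. For two triples, H\"older's inequality gives
\[
(b_1+b_2)^3\le(\Phi_1+\Phi_2)(a_1+a_2)(c_1+c_2),
\]
with equality only if the triples are proportional. If $N=1$, then $b=\Phi^{1/4}a^{1/4}c^{1/4}1^{1/4}$, and in the same way
\[
(b_1+b_2)^4\le2(\Phi_1+\Phi_2)(a_1+a_2)(c_1+c_2),
\]
with equality only if the triples are equal. In both cases, $\Phi$ at the midpoint of the triples is at most $(\Phi_1+\Phi_2)/2$.

We apply this to $(h_u,h_u',h_u'')$ and $(h_v,h_v',h_v'')$ and integrate over $(0,1)$. By \eqref{eq:fisher} we obtain the inequality. As $u\star v$ is continuous, it follows that $u\star v\in H^1(\RN)$, so (A) holds. Equality forces $h_u=h_v$ if $N=1$, and $h_u'/h_u=h_v'/h_v$ if $N=2$. \qed

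\subsection{Proof of Theorem \ref{thm:mult}}

Two layers interact through
\[
D(s,t)=\int_{B_s}\int_{B_t}|x-y|^{-\gamma}\,dy\,dx .
\]
For a contact interaction this would be $\min\{|B_s|,|B_t|\}$. The next lemma, proved in the Appendix, says that $D$ shares with the minimum the property of total positivity of order two. Deducing a single change of sign from this property is classical \cite{Karlin}.

\begin{lemma}\label{lem:tp}
If $0<t<t'$, then $s\mapsto D(s,t)/D(s,t')$ is nonincreasing.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
After multiplication by $\int\sigma\,K*(\rho\varphi)$, the assertion is linear in $\varphi$, and it is trivial for constants. So we may take $\varphi=\chi_{B_a}$. Choose $c\in(0,1)$ such that $g=\rho(\chi_{B_a}-c)$ satisfies $\int\sigma\,K*g=0$. We have to show that
\begin{equation}\label{eq:want}
\int_{B_r}\sigma\,K*g\,dx\ge0\qquad(r>0).
\end{equation}

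Write $\rho=\int\chi_{B_t}\,d\mu(t)$ and $\sigma=\int\chi_{B_s}\,d\tau(s)$, with $\mu=-d\rho$ and $\tau=-d\sigma$. Then
\[
g=\int\chi_{B_t}\,d\nu(t),\qquad \nu=(1-c)\,\mu|_{(0,a)}+\rho(a)\,\delta_a-c\,\mu|_{(a,\infty)} .
\]
Thus the layers of $g$ have positive weight up to radius $a$ and negative weight beyond it. Put
\[
P(s)=\int_{B_s}K*g\,dx=\int D(s,t)\,d\nu(t).
\]
By Lemma \ref{lem:tp}, $D(s,t)/D(s,a)$ is nonincreasing in $s$ for $t<a$ and nondecreasing in $s$ for $t>a$. Hence $P(s)/D(s,a)$ is nonincreasing. Moreover,
\[
\int P(s)\,d\tau(s)=0,\qquad \int_{B_r}\sigma\,K*g\,dx=\int P(\min\{s,r\})\,d\tau(s).
\]
If $P(r)\ge0$, then $P\ge0$ on $(0,r]$, and \eqref{eq:want} follows. If $P(r)<0$, then for $s>r$
\[
P(s)\le\frac{D(s,a)}{D(r,a)}P(r)\le P(r).
\]
So $P(\min\{s,r\})\ge P(s)$ for all $s$, and \eqref{eq:want} follows again.
\end{proof}

\section{Application: uniqueness of $L^2$-constrained minimizers}\label{sec:3}

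Let $N\le2$ and $\alpha_1,\dots,\alpha_m>0$. We minimize
\begin{align*}
J[u]={}&\sum_i\int_\RN\big(|\nabla u_i|^2+V_i|u_i|^2\big)dx\\
&-\frac12\sum_{i,j}\int_\RN\big(b_{ij}|u_i|^2+K_{ij}*|u_i|^2\big)|u_j|^2dx
\end{align*}
over all $u\in H^1(\RN,\C^m)$ with $\|u_i\|_{L^2}^2=\alpha_i$ and $\int V_i|u_i|^2<\infty$. Our hypotheses are these.
\begin{itemize}
\item[(H1)] $V_i\ge0$ is radial, nondecreasing and locally bounded.
\item[(H2)] $b_{ij}=b_{ji}\ge0$. The kernels $K_{ij}=K_{ji}\ge0$ are radial and nonincreasing, vanish at infinity, and lie in $L^q_{\rm loc}$ for some $q>1$.
\item[(H3)] The graph on $\{1,\dots,m\}$ in which $i,j$ are joined when $b_{ij}>0$ or $K_{ij}\not\equiv0$ is connected.
\end{itemize}

\begin{theorem}\label{thm:min}
Assume (H1)--(H3). Any two minimizers of $J$ coincide up to the following operations:
\begin{enumerate}
\item multiplication of each component by a constant phase;
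\item a common translation, if all $V_i$ are constant;
\item a common mass-preserving dilation, if $N=2$, all $V_i$ are constant and all $K_{ij}$ vanish.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $u$ be a minimizer, and let $u_i^*$ be the Schwarz rearrangement of $|u_i|$. By the inequalities of P\'olya--Szeg\H{o}, Hardy--Littlewood and Riesz, no term of $J$ increases when $u$ is replaced by $u^*$. So $u^*$ is a minimizer and every term is unchanged.

\begin{claim*}
Each $u_i^*$ satisfies (A).
\end{claim*}
We have $\Delta u_i^*=U_iu_i^*$, where
\[
U_i=V_i-\sum_j\big(b_{ij}(u_j^*)^2+K_{ij}*(u_j^*)^2\big)-\mu_i
\]
and $\mu_i$ is a Lagrange multiplier. The function $U_i$ is radial and nondecreasing, and it lies in $L^s_{\rm loc}$ for all $s<\infty$. Hence $u_i^*\in C^1(\RN)$ and $u_i^*>0$. Also
\[
r^{N-1}(u_i^*)'(r)=\int_0^rt^{N-1}U_iu_i^*\,dt .
\]
If this vanished at some $r_0>0$, then $U_i\ge0$ on $(r_0,\infty)$. So $u_i^*$ would be nondecreasing there, which is impossible. This proves the claim.

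\begin{claim*}
$u$ is obtained from $u^*$ by the operations (i) and (ii).
\end{claim*}
We use the theorem of Brothers and Ziemer \cite{BZ}: if $f\ge0$, $\|\nabla f\|_{L^2}=\|\nabla f^*\|_{L^2}$ and $\nabla f^*\ne0$ a.e., then $f$ is a translate of $f^*$. It gives $|u_i|=u_i^*(\cdot-a_i)$. Since $|u_i|$ is positive and continuous and $\|\nabla u_i\|_{L^2}=\|\nabla|u_i|\|_{L^2}$, the phase of $u_i$ is constant.

If $f$ is radial and strictly decreasing, and $g$ is radial, nonincreasing and nonconstant, then $\int f(\cdot-a)g<\int fg$ for $a\ne0$. This follows by writing $g$ as a superposition of layers. Since every term of $J$ is unchanged, we get $a_i=a_j$ whenever $i,j$ are joined, and $a_i=0$ whenever $V_i$ is nonconstant. The claim follows from (H3).

It remains to compare two minimizers $u,v$ whose components satisfy (A). Put $w_i=u_i\star v_i$. By Lemma \ref{lem:int} and Theorem \ref{thm:grad}, $w$ is admissible and
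\[
2J[w]\le J[u]+J[v]
\]
term by term. Hence every term gives equality. If $N=1$, Theorem \ref{thm:grad} yields $u=v$. If $N=2$, it yields $h_{v_i}=\kappa_ih_{u_i}$. By the last part of Lemma \ref{lem:int} and (H3), all $\kappa_i$ are equal, and they equal $1$ unless all $V_i$ are constant and all $K_{ij}$ vanish.
\end{proof}

We mention two consequences besides the Hartree problem of the Introduction.

For $N=2$, $m=1$ and $K_{11}=0$, $J$ is the attractive Gross--Pitaevskii energy, which has a minimizer in a confining trap below the critical coupling \cite{GS}. Uniqueness was known near that coupling for a class of traps \cite{GLW}. Theorem \ref{thm:min} gives it for every subcritical coupling and every radially nondecreasing confining trap.

For $N=1$, $m=2$, $V_i=K_{ij}=0$ and $b_{ij}>0$, the set of minimizers is orbitally stable \cite{GJ}. It had been identified in cases where the components are proportional \cite{NW}. By Theorem \ref{thm:min} it is a single orbit for all masses, so each ground state is orbitally stable.

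\section{Application to the Choquard equation}\label{sec:4}

In this section $N\ge1$, $K=|x|^{-\gamma}$, and
\begin{equation}\label{eq:range}
0<\gamma<N,\qquad p\ge2,\qquad (N-2)p<2N-\gamma .
\end{equation}
We use the following results of Moroz and Van Schaftingen \cite{MV}, valid under \eqref{eq:range}. Equation \eqref{eq:ch} has a ground state, and every ground state has a strict sign. Every $H^1$ solution lies in $L^1\cap C^2$ and in $W^{2,s}$ for all $s>1$, and it is smooth where it does not vanish.

For a positive solution $u$ we put
\[
W=K*u^p,\qquad q=Wu^{p-2},\qquad L\xi=-\Delta\xi+\xi-(p-1)q\xi-p\,u^{p-1}K*(u^{p-1}\xi).
\]

\begin{theorem}\label{thm:ch}
Assume \eqref{eq:range}. Up to translations, \eqref{eq:ch} has exactly one positive solution $u\in H^1(\RN)$. In particular, the ground state is unique up to translations and sign. The kernel of $L$ in $H^1(\RN,\R)$ is spanned by $\partial_1u,\dots,\partial_Nu$.
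\end{theorem}

The following preparatory lemma is proved in the Appendix.

\begin{lemma}\label{lem:prep}
After a translation, a positive solution $u\in H^1(\RN)$ is radial, and $q$ decreases strictly to $0$. If $\eta_u=-u'/u$, then $(1+r)\eta_u(r)/r$ extends to a positive continuous function on $[0,\infty]$, equal to $1$ at $\infty$.
\end{lemma}

In particular, $u$ and $\nabla u$ decay exponentially. The quantity $r\eta_u$ is familiar from the uniqueness theory of the local equation \cite{Kwong}. We compare it for two solutions by sweeping through dilations.

\begin{proof}[Proof of Theorem \ref{thm:ch}: uniqueness]
Let $u,v$ be positive radial solutions. For $\lambda\ge1$ put $v_\lambda(x)=v(\lambda x)$. Then
\begin{equation}\label{eq:dil}
-\Delta v_\lambda+\lambda^2v_\lambda=q_\lambda v_\lambda,\qquad q_\lambda=\lambda^{2+N-\gamma}(K*v_\lambda^p)\,v_\lambda^{p-2},
\end{equation}
and $q_\lambda$ is strictly decreasing. Define
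\[
\Theta(\lambda,r)=\frac{1+r}r\big(\lambda\eta_v(\lambda r)-\eta_u(r)\big).
\]
By Lemma \ref{lem:prep}, $\Theta$ is continuous on $[1,\infty)\times[0,\infty]$, and it is positive for large $\lambda$. Note that $\Theta(\lambda,\cdot)\ge0$ exactly when $v_\lambda/u$ is nonincreasing.

\begin{claim*}
If $\lambda>1$ and $\Theta(\lambda,\cdot)\ge0$, then $\Theta(\lambda,\cdot)>0$ on $[0,\infty]$.
\end{claim*}
Put $f=uv_\lambda$. The equations for $u$ and $v_\lambda$ give
\[
|\partial B_r|\,f(r)\big(\lambda\eta_v(\lambda r)-\eta_u(r)\big)=\int_{B_r}f\big(q_\lambda-q-(\lambda^2-1)\big)dx .
\]
Let $A=\int fq$ and $B=(\lambda^2-1)\int f$; both are positive. Letting $r\to\infty$, we find $\int fq_\lambda=A+B$. Therefore
\begin{equation}\label{eq:wr}
|\partial B_r|\,f\,\frac r{1+r}\,\Theta(\lambda,r)=A\big(F[fq_\lambda]-F[fq]\big)+B\big(F[fq_\lambda]-F[f]\big).
\end{equation}
Put $\sigma=u^{p-1}v_\lambda$, $\rho=u^p$ and $\varphi=(v_\lambda/u)^p$. These functions are nonincreasing, and
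\[
fq=\sigma\,K*\rho,\qquad fq_\lambda=\lambda^{2+N-\gamma}\,\varphi^{1-2/p}\,\sigma\,K*(\rho\varphi).
\]
Since $p\ge2$, \eqref{eq:cheb} and Theorem \ref{thm:mult} give
\[
F[fq_\lambda]\ge F[\sigma\,K*(\rho\varphi)]\ge F[fq].
\]
The last term of \eqref{eq:wr} is positive for $0<r<\infty$, by the strict form of \eqref{eq:cheb}. Moreover,
\[
\lim_{r\to0}\frac{F[fq_\lambda]-F[f]}{|B_r|}=f(0)\Big(\frac{q_\lambda(0)}{\int fq_\lambda}-\frac1{\int f}\Big)>0 .
\]
Thus $\Theta(\lambda,\cdot)>0$ on $[0,\infty)$. Finally $\Theta(\lambda,\infty)=\lambda-1>0$, and the claim is proved.

The set $\{\lambda>1;\ \Theta(\lambda,\cdot)\ge0\}$ is nonempty and closed in $(1,\infty)$. It is open by the claim and the compactness of $[0,\infty]$. Hence
\begin{equation}\label{eq:sweep}
\lambda\eta_v(\lambda r)\ge\eta_u(r)\qquad\text{for all }\lambda\ge1,\ r>0 .
\end{equation}
Taking $\lambda=1$ and exchanging $u$ and $v$, we get $\eta_u=\eta_v$. So $v=cu$ with $c>0$, and \eqref{eq:ch} gives $c=1$.
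\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ch}: nondegeneracy]
Clearly $L\partial_ju=0$. Let $L\xi=0$, with $\xi$ orthogonal in $L^2$ to all $\partial_ju$. We show that $\xi=0$.

\begin{claim*}
$\xi$ is radial.
\end{claim*}
This is a Perron--Frobenius argument, as in \cite{Lenzmann}. Let $e$ be a unit vector, $H=\{x\cdot e>0\}$, and let $\bar y$ be the reflection of $y$ in $\partial H$. On $H$ we have $\theta=-\partial_eu>0$ and $\tilde K(x,y)=K(x-y)-K(x-\bar y)>0$. Let $\zeta$ be the odd extension of $\theta\chi$, where $\chi\in C_c^\infty(H)$. Since $L\theta=0$,
\begin{align*}
\frac12\langle L\zeta,\zeta\rangle={}&\int_H\theta^2|\nabla\chi|^2dx\\
&+\frac p2\int_H\!\int_H\tilde K(x,y)\,(u^{p-1}\theta)(x)\,(u^{p-1}\theta)(y)\,(\chi(x)-\chi(y))^2dx\,dy .
\end{align*}
By density and Fatou's lemma, $\langle L\zeta,\zeta\rangle\ge2\int_H\theta^2|\nabla(\zeta/\theta)|^2$ for every odd $\zeta\in H^1$. The odd part of $\xi$ lies in the kernel of $L$, so it is a multiple of $\theta$. It is also orthogonal to $\theta$, so it vanishes. As $e$ is arbitrary, the claim holds.

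Put $\rho=u^p$. For radial functions $\varphi,\psi$ define
\begin{align*}
\mathcal B(\varphi,\psi)&=(p-2)\int\rho W\varphi\psi+p\int\rho\psi\,K*(\rho\varphi),\\
\mathcal B_0(\varphi,\psi)&=\mathcal B(\varphi,\psi)-\frac{\mathcal B(1,\varphi)\,\mathcal B(1,\psi)}{\mathcal B(1,1)},\qquad
C(r,t)=\mathcal B_0(\chi_{B_r},\chi_{B_t}).
\end{align*}
Then $\mathcal B(1,\psi)=(2p-2)\int\rho W\psi$, and $\mathcal B_0$ vanishes when one argument is constant. Since $p\ge2$, \eqref{eq:cheb} and Theorem \ref{thm:mult} with $\sigma=\rho$ show that $C\ge0$. We also have
\begin{equation}\label{eq:gs}
uL(u\varphi)=-\operatorname{div}(u^2\nabla\varphi)-(p-2)\rho W\varphi-p\,\rho\,K*(\rho\varphi).
\end{equation}

Let $z=r\eta_u$. By \eqref{eq:sweep} with $v=u$, we have $z'\ge0$. Differentiating \eqref{eq:dil} at $\lambda=1$ gives
\[
uL(-uz)=(2+N-\gamma)\rho W-2u^2 .
\]
We integrate this over $B_r$, using \eqref{eq:gs}, and subtract $F[\rho W](r)$ times its integral over $\RN$. Put $a(r)=|\partial B_r|u(r)^2$. Since $-z=\int_0^\infty z'(t)(\chi_{B_t}-1)\,dt$, the result is
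\begin{equation}\label{eq:super}
a(r)z'(r)-\int_0^\infty C(r,t)z'(t)\,dt=\delta(r),\qquad \delta=2\|u\|_{L^2}^2\big(F[u^2q]-F[u^2]\big).
\end{equation}
Here $\delta>0$ by the strict form of \eqref{eq:cheb}. In particular $z'>0$.

Let $\varphi$ be smooth, radial and compactly supported. Decomposing $\varphi$ into layers and using $C\ge0$, the symmetry of $C$ and \eqref{eq:super}, we obtain
\begin{align*}
\mathcal B_0(\varphi,\varphi)&=\iint C(r,t)\varphi'(r)\varphi'(t)\,dr\,dt\\
&\le\iint C(r,t)\frac{z'(t)}{z'(r)}\varphi'(r)^2\,dr\,dt=\int_0^\infty\Big(a-\frac\delta{z'}\Big)(\varphi')^2dr .
\end{align*}
For $\zeta=u\varphi$, this and \eqref{eq:gs} give
\[
\langle L\zeta,\zeta\rangle+\frac{2p-2}{\int\rho W}\Big(\int qu\zeta\Big)^2\ge\int_0^\infty\frac\delta{z'}\big((\zeta/u)'\big)^2dr .
\]
By density and Fatou's lemma, the last inequality holds for every radial $\zeta\in H^1$. Since $Lu=-(2p-2)qu$ and $L\xi=0$, we have $\int qu\xi=0$. Taking $\zeta=\xi$, we see that $\xi/u$ is constant, and then $\int qu\xi=0$ gives $\xi=0$.
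\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:tp}]
Let $M(s,t)=D(s,t)/(|B_s||B_t|)$. It is symmetric and homogeneous of degree $-\gamma$. The function $K*\chi_{B_t}$ is continuous and strictly decreasing. So $\partial_sM$ is continuous and negative, and likewise $\partial_tM$. By homogeneity and symmetry,
\[
s\,\partial_s\log M=\ell(s/t),\qquad \ell(\tau)+\ell(1/\tau)=-\gamma,\qquad -\gamma<\ell<0,
\]
with $\ell$ continuous. It suffices to show that $\ell$ decreases on $(0,1)$. Indeed, it then decreases on $(0,\infty)$, so $\partial_s\log D(s,t)$ increases with $t$, which is the assertion.

By the Fourier transform, $M$ is a positive constant times
\[
(st)^{-N/2}\int_0^\infty J_{N/2}(sk)J_{N/2}(tk)\,k^{\gamma-N-1}dk .
\]
The Weber--Schafheitlin formula \cite[\S13.4]{Watson} evaluates this integral. For $s<t$ it shows that $M$ is a positive constant times $t^{-\gamma}Y(s^2/t^2)$, where
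\[
Y(x)={}_2F_1(a,b;c;x),\qquad a=\frac\gamma2,\quad b=\frac{\gamma-N}2<0,\quad c=\frac N2+1 .
\]
Put $\vartheta=x\,d/dx$ and $y=\vartheta Y/Y=\ell(\sqrt x)/2$. Then $-a<y<0$ on $(0,1)$. The hypergeometric equation $\vartheta(\vartheta+c-1)Y=x(\vartheta+a)(\vartheta+b)Y$ becomes
\[
(1-x)\vartheta y=-y(y+c-1)+x(y+a)(y+b).
\]
Near $0$ we have $\vartheta y=(ab/c)x+O(x^2)<0$. Suppose that $\vartheta y$ has a first zero $x_0\in(0,1)$. Then $\vartheta^2y(x_0)\ge0$. But applying $\vartheta$ to the last equation gives
\[
(1-x_0)\,\vartheta^2y(x_0)=x_0\,(y(x_0)+a)(y(x_0)+b)<0 .
\]
Hence $\vartheta y<0$ on $(0,1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:prep}]
The functions $u$ and $W$ are bounded and continuous and tend to $0$ at infinity. Moreover $W\in L^s$ for $s>N/\gamma$.

For the symmetry we use moving planes, as in \cite{MZ}; we give the argument in order to cover the whole range \eqref{eq:range}. Let $H=\{x\cdot e>\lambda\}$, and denote reflection in $\partial H$ by a bar. Put $\zeta=(u-\bar u)_+\chi_H$ and $\Omega=\{\zeta>0\}$. For $x\in H$,
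\[
W-\bar W=\int_H\big(K(x-y)-K(x-\bar y)\big)(u^p-\bar u^p)\,dy\le p\,K*(u^{p-1}\zeta).
\]
Since $p\ge2$, it follows that on $\Omega$
\[
Wu^{p-1}-\bar W\bar u^{p-1}\le(p-1)q\zeta+p\,u^{p-1}K*(u^{p-1}\zeta).
\]
We test the equation for $u-\bar u$ with $\zeta$. The H\"older, Sobolev and Hardy--Littlewood--Sobolev inequalities give, for a fixed large $s$,
\[
\|\zeta\|_{H^1}^2\le C\Big(\|W\|_{L^s(\Omega)}+\|u^{p-1}\|_{L^{2N/(N-\gamma)}(\Omega)}^2\Big)\|\zeta\|_{H^1}^2 .
\]
So $\zeta=0$ whenever the bracket is small, and in particular for large $\lambda$. If $\zeta=0$ for some $\lambda$, then $W\le\bar W$ in $H$, and the strong maximum principle gives either $u\equiv\bar u$ or $u<\bar u$ in $H$. In the second case the bracket is small for all nearby $\lambda$, by dominated convergence.

Since $u$ is positive and vanishes at infinity, $\lambda$ cannot be decreased indefinitely. So it reaches a plane of symmetry, away from which $u$ is nonincreasing. This holds for every direction $e$. Hence $u$ is radial and nonincreasing about some point, which we take to be $0$. Then $W$ is strictly decreasing, and so is $q$.

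We have
\[
r^{N-1}u'(r)=\int_0^rt^{N-1}(1-q)u\,dt .
\]
As in Section \ref{sec:3}, this implies $u'<0$ for $r>0$. It also forces $q(0)>1$, and it gives $\eta_u(r)/r\to(q(0)-1)/N>0$ as $r\to0$. Finally, $\eta=\eta_u$ satisfies
\[
\eta'=\eta^2-\frac{N-1}r\eta+q-1 .
\]
Fix $\varepsilon\in(0,1)$. If $\eta\ge1+\varepsilon$ at a sufficiently large radius, then $\eta$ blows up at a finite radius. If $\eta\le1-\varepsilon$ at a sufficiently large radius, then $\eta$ becomes negative. Both are impossible, so $\eta\to1$.
\end{proof}

\end{document}
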